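\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\RR}{\mathbb R}
\newcommand{\AAA}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\GG}{\mathcal G}
\newcommand{\TT}{\mathcal T}
\newcommand{\II}{\mathcal I}
\newcommand{\JJ}{\mathcal J}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\sB}{\mathsf B}
\newcommand{\nn}{\mathbf n}
\newcommand{\bl}{\mathbf l}
\newcommand{\bt}{\mathbf t}
\newcommand{\kb}{\overline k}
\newcommand{\Hb}{\overline H}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\disc}{disc}
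\DeclareMathOperator{\Boxx}{Box}
\DeclareMathOperator{\rig}{rig}
\numberwithin{equation}{subsection}
\newtheorem{mydef}[equation]{Definition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{conj}[equation]{Conjecture}

\title{The Manin conjecture for gerbes over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the conjectures of Darda and Yasuda on rational points of Deligne--Mumford stacks over global function fields with large constant field. We prove their Manin conjecture for every tame stack of dimension zero and, over $\FF_q(t)$, for every tame gerbe over a split toric stack. The stabilizer is an arbitrary finite group of order prime to the characteristic, and the Galois action on it may be wildly ramified. We also prove their Batyrev--Manin conjecture, for an open cone of heights, on every tame stack with non-trivial generic stabilizer whose rational points are not thin. All the asymptotic formulas have a power saving. The proof uses the weak Lefschetz theorem and the Riemann hypothesis in place of homological stability.
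\end{abstract}
\maketitle

\section{Introduction}
\subsection{Manin conjecture for stacks}
Darda and Yasuda \cite{DY1} have proposed a conjecture that contains both Manin's conjecture on Fano varieties and Malle's conjecture on field extensions. A related prediction for the exponent of growth is made in \cite{ESZB}. The conjecture is stated over number fields, and its authors note that their framework carries over to tame stacks over global function fields. This is our setting.

Let $C$ be a smooth projective geometrically connected curve of genus $g$ over $k=\FF_q$, of characteristic $p$. Let $F$ be its function field, and put $F_r=F\otimes\FF_{q^r}$. A \emph{nice stack} is a smooth, proper, geometrically irreducible Deligne--Mumford stack $\XX\ne\Spec F$ over $F$, with projective coarse space and with stabilizers of order prime to $p$. Rational points are counted up to isomorphism. A set of points is \emph{thin} if it is covered by finitely many representable, generically finite, non-birational morphisms from integral stacks.

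The \emph{sectors} of $\XX$ are the connected components of the stack $\JJ_0\XX$ of pairs $(x,\widehat\mu\to\Aut(x))$. Those other than $\XX$ itself are \emph{twisted}. For every place $v$ outside a finite set $S_0$, a point $y$ has a residue $\psi_v(y)$, which is a sector. A \emph{raising function} is a real function $c$ on the sectors with $c(\XX)=0$. Together with a line bundle $L$ it defines the height
\[
H_{L,c}(y)=H_L(y)\prod_{v\notin S_0}q_v^{c(\psi_v(y))}.
\]
We always take $S_0$ sufficiently large; other choices change the height by a bounded factor. Let $j_c(\XX)$ be the number of twisted sectors with $\age+c=1$. One calls $c$ \emph{adequate} if $\age+c\ge1$ on all twisted sectors and, when $\dim\XX=0$, also $j_c(\XX)\ge1$.

Over a function field, leading constants oscillate periodically. We use the following precise form of an asymptotic formula.

\begin{mydef}
A function $N(B)$ \emph{has type $b$} if
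\[
N(B)=B\sum_{i=0}^{b-1}C_i(\log_qB)(\log B)^i+O(B^{1-\eta})
\]
for some $\eta>0$ and some bounded periodic functions $C_i$ with $\inf C_{b-1}>0$.
\end{mydef}

The conjecture, strengthened here by the power saving, reads as follows.

\begin{conj}[{\cite[Conjecture 5.6]{DY1}}]\label{conj}
Let $\XX$ be a nice Fano stack with Zariski dense rational points, and let $c$ be adequate. There is a thin set $Z$ such that
\[
\#\{y\in\XX(F)-Z\mid H_{\omega_\XX^{-1},c}(y)\le B\}
\]
has type $\rho(\XX)+j_c(\XX)$, where $\rho(\XX)$ is the Picard number.
\end{conj}

\subsection{Earlier work}
The closest results are the following.
\begin{itemize}
\item Over number fields, Darda and Yasuda use harmonic analysis to treat classifying stacks of commutative group schemes \cite{DY2}, and split toric stacks with $c=1-\age$ \cite{DY3}. Darda and Han \cite{DH} treat modular curves. All these stacks have commutative stabilizers.
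\item For a constant group $G$ over $\FF_q(t)$, with $q$ large and prime to $|G|$, Landesman and Levy \cite{LL1} find the order of magnitude of the number of $G$-extensions, and a periodic asymptotic formula for the reduced discriminant. They prove homological stability for Hurwitz spaces, extending \cite{EVW}. An earlier upper bound is in \cite{ETW}, and related work of Santens is reported in \cite{KM}.
\item Homological stability for Hurwitz modules, which describe covers of punctured surfaces, is proved in \cite{LL2}.
\end{itemize}
The topological results reach finite fields by lifting to characteristic zero. A wildly ramified Galois cover of curves need not lift, so they do not apply directly to a general group scheme.

\subsection{Gerbes}
A nice stack of dimension zero is a finite gerbe. It can be written $[\Spec K/E]$, where $K/F$ is finite Galois and $E\to\Gal(K/F)$ is a surjection of finite groups whose kernel has order prime to $p$. There is no restriction on $K/F$.

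\begin{thm}[Manin conjecture in dimension zero]\label{thmA}
Let $\XX=[\Spec K/E]$ be a nice stack of dimension zero with $\XX(F)\neq\emptyset$. Let $S_0\neq\emptyset$ contain the places ramified in $K$. Suppose that $q$ exceeds a bound depending only on $|E|$, $g$, $\deg S_0$ and $\deg\disc(K/F)$. Then Conjecture~\ref{conj} holds for $\XX$ and every adequate $c$.
\end{thm}

This covers torsors under every finite \'etale group scheme of order prime to $p$, which is the function field form of the conjecture of \cite{DY2}; compare the twisted Malle conjecture of \cite{Al}. The next theorem extends the function field analogue of \cite{DY3} to non-commutative stabilizers and to all adequate raising functions.

\begin{thm}[Manin conjecture for gerbes over toric stacks]\label{thmB}
Let $F=\FF_q(t)$. Let $\XX$ be a nice stack that is a gerbe over a split toric stack, and suppose that $\XX$ has a rational point above the open torus. Let $c$ be adequate, and give $\omega_\XX^{-1}$ its toric metric. Then the conclusion of Conjecture~\ref{conj} holds for $\XX$ over $F_r$, for all sufficiently large $r$.
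\end{thm}

Here $\XX$ need not be Fano, and the gerbe need not be constant. Our estimates in dimension zero are uniform in the gerbe, so they can be summed over an arbitrary base. Call a sector \emph{dominant} if it dominates $\XX$.

\begin{thm}[An open cone of heights]\label{thmC}
Let $\XX$ be any nice stack with non-trivial generic stabilizer such that $\XX(F)$ is not thin. There is an ample line bundle $L_0$ such that the following holds over $F_r$ for all sufficiently large $r$. Let $L$ be an $\RR$-line bundle with $L-L_0$ ample. Let $c$ be adequate, and suppose that $\age+c=1$ on exactly $b\ge1$ twisted sectors, all of them dominant. Then, outside a thin set, the number of points with $H_{L,c}\le B$ has type $b$.
\end{thm}

The positive multiples of these pairs $(L,c)$ form a non-empty open cone. On this cone the theorem is the Batyrev--Manin conjecture \cite[Conjecture 9.6]{DY1}; see Remark~\ref{ab}. We prove nothing over number fields, and we do not identify the leading coefficients with the constants predicted in \cite{LS}.

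The proof counts points $y$ of a finite gerbe with an auxiliary weight $W_y$, which is essentially the inverse of the zeta function of a curve attached to $y$. The weighted count is the trace of a complex on a finite cover of a symmetric power of $C$. The weak Lefschetz theorem and the pigeonhole principle show that this complex has no cohomology in a linear range of top degrees. The Riemann hypothesis for curves then allows us to remove the weight, and only the predicted poles remain.

The large $q$ strategy and the use of blocks of equal monodromies come from \cite{EVW}. Our complex is a geometric counterpart of the Koszul quotients in \cite{LL1}; see also \cite{BM}. Perverse sheaves on symmetric powers are related to this subject in \cite{KS}, and we use Katz's bound for Betti numbers in the manner of \cite{Sa}. The appeal to the Riemann hypothesis replaces the computation of stable homology in \cite{LL1}.

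Section~\ref{sec:gerbes} describes the moduli of points of a finite gerbe. Section~\ref{sec:coh} proves the cohomological estimate, Section~\ref{sec:zeta} proves Theorem~\ref{thmA}, and Section~\ref{sec:pos} proves Theorems~\ref{thmB} and~\ref{thmC}.

\section{Finite gerbes}\label{sec:gerbes}
Cohomology is geometric $\ell$-adic cohomology, with $\ell\ne p$.

\subsection{Global situation}
\subsubsection{}
Let $1\to G\to E\to Q\to1$ be an extension of finite groups with $p\nmid|G|$. Let $K$ be a $Q$-Galois algebra over $F$, and put $\GG=[\Spec K/E]$. A point $y\in\GG(F)$ is an $E$-torsor whose quotient by $G$ is identified with $\Spec K$. It gives a homomorphism $\Gamma_F\to E$ from the absolute Galois group, up to conjugacy.

Let $C'$ be the normalization of $C$ in $K$. Let $S\ne\emptyset$ be a finite set of places containing those ramified in $K$, and put
\[
U=C-S,\qquad \GG_U=[C'_U/E],\qquad\kappa=\deg S+\deg\disc(K/F).
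\]
The letter $A$ denotes a constant that depends only on $|E|$ and $g$, and may be enlarged from one line to the next.

Fix a multiple $e\ge2$ of $|G|$ prime to $p$. Let $\II\to\GG_U$ be the finite \'etale cover of non-trivial homomorphisms from $\mu_e$ to the stabilizer. The set $\cS$ of its connected components is the set of twisted sectors.

A point $y$ is ramified along a reduced divisor $D_y\subset U$. For $v\in D_y$, the sector $\psi_v(y)$ is given by the tame inertia at $v$. Define $\nn(y)\in\NN^{\cS}$ by
\[
n_\YY(y)=\sum_{\psi_v(y)=\YY}\deg v .
\]
For $\nn\in\NN^\cS$ we write $n=|\nn|$ for the sum of the entries. The curve $I_y=y^*\II$ is finite \'etale over $U-D_y$, of degree less than $e$.

For $z\in C(\kb)$, let $F_z$ be the fraction field of the strict henselization at $z$. A \emph{condition} $\sigma$ is a Frobenius-stable choice of an isomorphism class in $\GG(F_z)$ for every $z\in S(\kb)$. The kernel of $\Gamma_{F_z}\to Q$ has procyclic prime-to-$p$ quotient, so there are at most $|G|^{|Q|+1}$ classes at each $z$. Hence there are at most $A^{\deg S}$ conditions.

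\subsubsection{}
Call $y$ \emph{full} if the image of $\Gamma_{F\kb}$ in $E$ contains $G$. Put $m=e\cdot|E|!$.

\begin{lem}\label{full}
\begin{enumerate}
\item All full points of $\GG(F)$ have automorphism groups of the same order. If $y$ is full, then $I_y\to\II$ is bijective on geometric components.
\item A point over $F\kb$ that has inertia in every component of $\II_{\kb}$ is full.
\item The points that are not full form a thin set.
\item There are finite gerbes $\GG_i$, finite \'etale covers $\GG_{i,U}\to\GG_U$ and rational numbers $\lambda_i$ with the following property. For $r\equiv1\bmod m$ and $y\in\GG(F_r)$, the sum $\sum_i\lambda_i\#\{\text{lifts of $y$ to $\GG_i$}\}$ is $1$ if $y$ is full and $0$ otherwise.
\end{enumerate}
\end{lem}
\begin{proof}
A full point has the same image in $E$ as $\pi_1(\GG_U)$, both arithmetically and geometrically. This gives (1).

For (2), let $M$ be the image of $\Gamma_{F\kb}$. The components of $\II_{\kb}$ correspond to the non-trivial $GM$-conjugacy classes in $G$. The group $M\cap G$ meets all of them and is normalized by $M$, so it meets every conjugacy class of $G$. By Jordan's theorem it equals $G$.

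For (3) and (4), write $\GG=[\Spec(K\otimes\FF_{q^m})/\widetilde E]$ with $\widetilde E=E\times\ZZ/m$. A point $y$ is full if and only if its image $M_y\subset\widetilde E$ contains $G\times0$. It lifts to the cover $[\Spec(K\otimes\FF_{q^m})/M_y]$, and this proves (3). For a subgroup $M$, the number of lifts of $y$ to the corresponding cover is $\#(\widetilde E/M)^{M_y}$. Burnside's table of marks is invertible, so the indicator of the full points is a rational combination of these numbers. Take for the $\GG_i$ those components of the covers that are gerbes over $F$. The other components have no $F_r$-points.
\end{proof}

\subsection{Hurwitz schemes}
\subsubsection{}
Let $C^{(n)}$ be the symmetric power. For an open $V\subset C$, let $\Conf_nV\subset C^{(n)}$ be the scheme of reduced divisors in $V$.

A \emph{decoration datum} $\phi$ is a finite list of pairs $(v_i,\JJ_i)$, where $v_i$ is a place of $U$ and $\JJ_i\to\GG_U$ is a finite \'etale cover. Places may be repeated. Put $V=U-\{v_i\}_i$. A \emph{decoration} of a point $y$ unramified at the $v_i$ is a lift of each $y|_{v_i}$ to $\JJ_i$. Let $\phi(y)$ be the number of decorations, taken to be zero if $y$ is ramified at some $v_i$.

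An object of $\GG(U-D)$ is a $G$-torsor over the preimage of $U-D$ in $C'$, with a descent datum. Since $p\nmid|G|$, these torsors form a locally constant stack as $D$ varies in $\Conf_nV$ \cite[XIII]{SGA1}. We obtain a finite \'etale scheme
\[
H_n^\phi\longrightarrow\Conf_nV
\]
whose geometric fibre at $D$ is the set of isomorphism classes of decorated objects that are ramified at every point of $D$. The multidegree $\nn$, the classes at $S$ and the property of being full are locally constant on it. With the evident notation,
\[
\#H^\phi_{\nn,\sigma}(k)=\sum_{y\in\sigma,\ \nn(y)=\nn}\frac{\phi(y)}{\#\Aut(y)},
\]
where $y\in\sigma$ means that $y\in\GG(F)$ satisfies $\sigma$. We omit $\phi$ when the list is empty.

\subsubsection{}
We use the following bound of Katz \cite[Theorem 12]{Ka}. If a subscheme of $\AAA^N$ is defined by $r$ equations of degree at most $d$, then the sum of its compactly supported Betti numbers is at most $3(d+2)^{N+r}$.

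\begin{prop}\label{betti}
One has $\sum_i\dim H^i_c(H_n,\Ql)\le A^{n+\kappa}$.
\end{prop}
\begin{proof}
We work over $\kb$. In this proof, ``bounded'' and $O(\cdot)$ refer to constants depending on $|E|$ and $g$. Choose a finite map $C\to\PP^1$ of degree at most $g+1$, and let $\cV'$ be the direct image of $\mathcal O_{C'}$.

A point of $H_n$ gives a smooth projective curve $Y$ with an action of $E$ and with $Y/G=C'$. The direct image of $\mathcal O_Y$ is a bundle $\cV=\bigoplus\mathcal O(-a_i)$ of bounded rank with $a_i\ge0$. By Riemann--Hurwitz, $\sum a_i=O(n+\kappa)$. So there are at most $A^{n+\kappa}$ possible bundles, and we fix one.

Consider the following data: a commutative algebra structure on $\cV$, an action of $E$ on this algebra, an equivariant algebra map $\iota\colon\cV'\to\cV$, and a linear map $\tau\colon\cV\to\cV'$ with $\tau\iota=1$ and $\iota\tau=|G|^{-1}\sum_{\gamma\in G}\gamma$. They form an affine scheme given by $O(n+\kappa)$ equations of degree at most $3$ in $O(n+\kappa)$ variables. If $Y=\Spec\cV$ is smooth, then $Y\to C'$ is generically a $G$-torsor, by comparison of degrees.

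For each $z\in S(\kb)$, we specify whether some $\gamma\in G-\{1\}$ has a fixed point above $z$. This is a condition on the vanishing of boundedly many polynomials of bounded degree, namely products of minors. Smoothness of $Y$ above $u_0\in\PP^1$ depends only on the algebra $\cV/(u-u_0)^2\cV$. Above $\infty$ it is therefore a condition of the same kind. Above $\AAA^1$ it says that boundedly many polynomials $f_i(u)$ have no common root. Their degrees are at most some $d=O(n+\kappa)$, and their coefficients have bounded degree in our variables. We also specify $\max\deg f_i$. The locus of smooth $Y$ is now divided into at most $A^{n+\kappa}$ strata.

A condition that constants $\varphi_i$ do not all vanish is expressed by an equation $\sum b_i\varphi_i=1$. The condition on the $f_i$ is expressed by $\sum b_i(u)f_i(u)=1$ with $\deg b_i\le d$. The auxiliary variables form an affine space bundle over the stratum. By Katz's bound, every stratum $M$ has total Betti number $\beta(M)\le A^{n+\kappa}$.

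The fixed loci of tame automorphisms of a smooth family are smooth. Hence, over a reduced stratum $M$, the branch divisor in $U$ is finite \'etale. The part of $M$ where it has degree $n$ is an $\Aut(\cV)$-torsor over a locally closed substack of the Hurwitz stack, and these substacks partition the Hurwitz stack. The group $\Aut(\cV)$ is connected and has bounded total Betti number. If $\beta_i$ are the compactly supported Betti numbers of the substack, the Leray spectral sequence gives $\beta_i\le\beta(M)+A\sum_{j>i}\beta_j$. Since $\beta_i=0$ for $i>2n$, descending induction concludes the proof.
\end{proof}

\subsection{Local situation}
We describe the Hurwitz scheme near an arbitrary divisor, which may be non-reduced and may meet $S$.

\subsubsection{}
We work over $\kb$. Fix $D_0=\sum n_zz\in C^{(n)}(\kb)$, and let $\Lambda$ be the union of its support with $C-V$. Let $\Delta$ be the henselization of $C^{(n)}$ at $D_0$, and let $\Delta_z$ be that of $C^{(n_z)}$ at $n_zz$. Then $\Delta$ is the henselization of $\prod_{z\in\Lambda}\Delta_z$, and the universal divisor splits as $D=\sum D_z$.

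Let $\Omega$ be an algebraic closure of the function field of $\Delta$, and let $\overline\Delta$ be the normalization of $\Delta$ in $\Omega$. Let $\mathsf M_z$ be the preimage of $U_\Omega-D$ in the henselization of $C\times\overline\Delta$ at $z$. It plays the role of a disc with punctures.

\begin{prop}\label{patch}
The geometric generic fibre of $H_n^\phi$ over $\Delta$ is
\[
\coprod_{y_0}\Big(\prod_{z\in\Lambda}P_z(y_0)\Big)\Big/\Aut(y_0),
\]
where $y_0$ runs over the classes in $\GG(C-\Lambda)$. Here $P_z(y_0)$ is the set of decorated objects of $\GG(\mathsf M_z)$, ramified along all of $D_z$, with an identification of their specialization to $F_z$ with $y_0$. The Galois group of $\Delta$ acts on $P_z(y_0)$ through that of $\Delta_z$.

If $z\in V$, an \'etale coordinate at $z$ identifies $\GG(\mathsf M_z)$ with the groupoid of $G$-torsors on $\AAA^1_\Omega-D_z$.
\end{prop}
\begin{proof}
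Let $j\colon U_\Omega-D\to C\times\overline\Delta$ be the natural map. The scheme $\overline\Delta$ is henselian with residue field $\kb$. By proper base change for stacks \cite[VII, 2.2.11]{Gi}, the global sections of $j_*\GG$ are the sections of its restriction to the closed fibre $C$. On $C-\Lambda$ this restriction is $\GG$, because smooth morphisms are locally $1$-aspherical away from $p$ \cite[XV, 2.1]{SGA4}. Its stalk at $z$ is $\GG(\mathsf M_z)$. Gluing along $\Lambda$ gives a Galois equivariant equivalence
\begin{equation}\label{glue}
\GG(U_\Omega-D)\simeq\GG(C-\Lambda)\times_{\prod_z\GG(F_z)}\prod_z\GG(\mathsf M_z).
\end{equation}
The functor $\GG(\mathsf M_z)\to\GG(F_z)$ is faithful, since $\mathsf M_z$ is connected. The Galois group acts trivially on the closed fibre. Decorations at $z$ and ramification along $D_z$ are read on $\mathsf M_z$. This proves the displayed formula.

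We next show that $\GG(\mathsf M_z)$ is unchanged if it is formed over $\Delta_z$ in place of $\Delta$. By descent along $C'\to C$, it suffices to treat $G$-torsors at a point $z'\in C'$ above $z$. Let $D'$ be the part of the preimage of $D\cup S$ that specializes to $z'$. It is defined over $\Delta_z$. Choose another point $z''$ on the same component of $C'$, and apply \eqref{glue} to $G$-torsors on $C'-(D'\cup z'')$, over both bases. The two left sides agree, because prime-to-$p$ torsors are invariant under extension of algebraically closed fields. Every $G$-torsor over $F_{z'}$ extends to $C'-\{z',z''\}$, by the structure of the prime-to-$p$ fundamental group, and the factor at $z''$ is non-empty. Hence the two local groupoids at $z'$ have the same fibre over every torsor over $F_{z'}$. They are therefore equivalent.

For the last assertion, trivialize $\GG$ near $z$ and apply \eqref{glue} to $BG$ on $\PP^1$ with $S=\{\infty\}$. The restriction functors from $G$-torsors on $\mathbb G_m$ to $G$-torsors over $F_0$ and $F_\infty$ are equivalences.
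\end{proof}

\subsubsection{}
Let $\Hb$ be the normalization of $C^{(n)}$ in $H=H_n^\phi$. Its points above $D_0$ are the Galois orbits in Proposition~\ref{patch}. Let $\Hb^+\subset\Hb$ be the open preimage of the divisors that are supported in $V$ and have all multiplicities at most $e$.

\begin{mydef}
A point of $\Hb^+$ has a \emph{bubble} at $z$ if $n_z=e$ and its torsor on $\mathsf M_z$ is induced from the Kummer torsor $w^e=f$ by a non-trivial homomorphism $\mu_e\to G$. Here $f$ is an equation of $D_z$.
\end{mydef}

By the last assertion of Proposition~\ref{patch}, this property is locally constant along the locus where $z$ is a point of multiplicity $e$. So the points having a bubble form a closed subset $\sB\subset\Hb^+$. Let $\sB_s\subset\Hb^+$ be the locus where there are exactly $s$ bubbles and all other points of the divisor are simple.

\begin{lem}\label{strata}
The map $\Hb\to C^{(n)}$ is \'etale along $\sB_s$. The scheme $\sB_s$ is the coarse moduli space of decorated objects $y$ with $\deg D_y=n-es$, together with $s$ unordered points of $I_y$ lying above distinct points of $V-D_y$. The corresponding component of $H$ has the same classes at $S$ as $y$. Its multidegree is obtained from $\nn(y)$ by adding $e$ in the sector of each chosen point.
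\end{lem}
\begin{proof}
At simple points and at bubbles, the local torsors are Kummer torsors defined over $\Delta_z$. The corresponding elements of $P_z(y_0)$ are fixed by Galois, which proves that the map is \'etale. If $n_z=1$, then $P_z(y_0)$ is a point when $y_0$ is ramified at $z$ and is empty otherwise. A bubble has trivial specialization to $F_z$. So bubbles occur in $P_z(y_0)$ only when $y_0$ is unramified at $z$, and they then correspond to the non-trivial homomorphisms $\mu_e\to\Aut(y_0|_z)$. At points of $C-V$, which have $n_z=0$, the local object is that of $y_0$. The assertions follow from Proposition~\ref{patch}, with $y=y_0$.
\end{proof}

Return to an arbitrary $D_0$. Let $\overline P_z$ be the normalization of $\Delta_z$ in $P_z(y_0)$, and define $\overline P{}_z^+$ and its bubble locus in the same way as for $\Hb$. A bubble at a point specializing to $z$ is detected on $\mathsf M_z$. Hence, over $\Delta$, the preimage of $\sB$ in $\prod\overline P{}^+_z$ is the union of the preimages of these bubble loci.

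\begin{lem}\label{pigeon}
If $z\in V$ and $n_z\ge e^2$, then every component of $\overline P{}_z^+$ meets the bubble locus.
\end{lem}
\begin{proof}
Put $\nu=n_z$, and let $R$ be the ring of Witt vectors of $\kb$. Let $M\to\Conf_\nu\AAA^1_R$ be the Hurwitz scheme of $G$-torsors on the affine line, and let $\overline M$ be the normalization of $\AAA^\nu_R$ in it.

The normalization of $\AAA^\nu_{\kb}$ in a component of $M_{\kb}$ is a normal cone for the scaling action. It therefore stays irreducible over the henselization at the origin. By Proposition~\ref{patch}, it suffices to find a bubble in each of these cones.

Every connected component of $M$ has connected special fibre. This is tame specialization, as in \cite[Proposition 7.7]{EVW}. Over $\mathbb C$, a component is a braid orbit of $\nu$-tuples of non-trivial elements of $G$, up to conjugacy. Some element occurs $e$ times in such a tuple, and braid moves bring these $e$ entries, unchanged, to the front. Letting the first $e$ points collide produces a bubble. So every component of $\overline M$ meets $\sB_1$ in characteristic zero.

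Formula \eqref{glue} and Lemma~\ref{strata} hold for $M$ over $R$, with the same proofs. Thus $\sB_1$ is finite \'etale over the connected $R$-scheme of divisors with one point of multiplicity $e$ and $\nu-e$ simple points, and $\overline M\to\AAA^\nu_R$ is \'etale along it. Every component of $\sB_1$ therefore has a point in characteristic $p$, which is the required bubble.
\end{proof}

\section{Cohomology}\label{sec:coh}
\subsection{A complex and its trace}
Consider the open immersions
\[
H\xrightarrow{\ j\ }\Hb^+-\sB\xrightarrow{\ b\ }\Hb^+\xrightarrow{\ a\ }\Hb,
\]
and put $\cF=Rb_*j_!\Ql$. Let $X_e\subset\AAA^{e-1}$ be the variety of squarefree monic polynomials of degree $e$ whose roots have sum zero. Since $p\nmid e$, it has $q^{e-1}-q^{e-2}$ points over $k$.

\begin{lem}\label{stalk}
The stalks of $\cF$ vanish outside $\bigcup_s\sB_s$. At a point of $\sB_s$, the stalk is the tensor product of $s$ copies of $R\Gamma_c(X_e,\Ql)[1]$, one for each bubble.
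\end{lem}
\begin{proof}
By Proposition~\ref{patch} and the K\"unneth formula, $\cF$ is locally a direct summand of the direct image of an external product, with one factor for each point of the divisor. A multiple point that is not a bubble contributes a factor $j_!\Ql$, whose stalk is zero.

At a bubble, the local model is the space $\AAA^1\times\AAA^{e-1}$ of monic polynomials of degree $e$, and $b$ removes $\AAA^1\times0$. Let $i$ be the inclusion of the origin in $\AAA^{e-1}$, and extend $\Ql$ by zero from $X_e$. The stalk in question is $i^!$ of this sheaf, shifted by $[1]$. The scaling action contracts $\AAA^{e-1}$ to the origin, so $i^!$ equals $R\Gamma_c$.
\end{proof}

For $v\in U-D_y$, let $a_{v,\YY}(y)$ be the number of points of $I_y$ that lie above $v$, are rational over its residue field, and belong to the sector $\YY$. In the variables $\bt=(t_\YY)_{\YY\in\cS}$, put
\begin{align*}
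\mu(y)&=\frac{q^{-|\nn(y)|}\,\bt^{\nn(y)}}{\#\Aut(y)},\\
W_y^V&=\prod_{v\in V-D_y}\Big(1-(1-q_v^{-1})q_v^{-1}\sum_\YY a_{v,\YY}(y)\,t_\YY^{e\deg v}\Big).
\end{align*}
A bubble at a place $v$ has trace $-(q_v^{e-1}-q_v^{e-2})$. So Lemmas~\ref{strata} and~\ref{stalk} and the trace formula give
\begin{equation}\label{trace}
[\bt^\nn]\sum_{y\in\sigma}\phi(y)\mu(y)W_y^V=q^{-n}\sum_i(-1)^i\operatorname{tr}\big(\mathrm{Fr}\mid H_c^i(\Hb^+_{\nn,\sigma},\cF)\big).
\end{equation}

\subsection{Vanishing}
\begin{prop}\label{vanish}
One has $H_c^{2n-i}(\Hb^+,\cF)=0$ for $i<\lfloor n/e^3\rfloor$.
\end{prop}
\begin{proof}
Put $\nu=\lfloor n/e^3\rfloor$, and let $\cK$ be the direct image of $Ra_*b_!Rj_*\Ql$ under the finite map $\Hb\to C^{(n)}$. By Verdier duality, we have to show that $H^i(C^{(n)},\cK)=0$ for $i<\nu$.

The stratum $\sB_s$ has dimension $n-s(e-1)$, and on it the stalks of $\cF$ lie in degrees at most $s(2e-3)$. Since $s\le n/e$, the complex $a_!\cF$ lies in perverse degrees at most $2n-2n/e$. Dually, $\cK$ lies in perverse degrees at least $2n/e$.

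Choose distinct points $z_1,\dots,z_\nu\in V(\kb)$, and let $Y\subset C^{(n)}$ be the locus of divisors containing $e^2(z_1+\dots+z_\nu)$. Impose these $e^2\nu\le n/e$ points one at a time. This stratifies $C^{(n)}-Y$ by smooth varieties of the form $(C-z)^{(n-h)}$, with $0\le h<n/e$. They are affine. Restriction to a smooth subvariety of codimension $h$ lowers perverse degrees by at most $h$. By Artin vanishing \cite[4.1]{BBD}, we get $H^i_c(C^{(n)}-Y,\cK)=0$ for $i\le n/e$. In this range, $H^i(C^{(n)},\cK)$ injects into $H^i(Y,\cK)$.

It remains to see that the stalk of $\cK$ at any $D_0\in Y$ lies in degrees at least $\nu$. By Proposition~\ref{patch} and the K\"unneth formula, it is a direct summand of
\[
\bigoplus_{y_0}\bigotimes_{z\in\Lambda}R\Gamma(\overline P{}^+_z,\,b_!Rj_*\Ql).
\]
Each factor lies in non-negative degrees. Since $\overline P{}_z^+$ is normal, $H^0$ of a factor is the space of locally constant functions on $\overline P{}^+_z$ that vanish on the bubble locus. By Lemma~\ref{pigeon}, it is zero for $z=z_1,\dots,z_\nu$.
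\end{proof}

\subsection{Weights}
The weights of $\cF$ exceed its degrees, so Proposition~\ref{vanish} does not yet bound \eqref{trace}. The missing saving comes from the sign with which bubbles are permuted.

\begin{lem}\label{sign}
Let $\pi\colon I\to V'$ be a finite \'etale cover of degree at most $e$ of a smooth connected affine curve over $\kb$. Let $\mathcal M_s$ be the sheaf on $V'^{(s)}$ of anti-invariants of the symmetric group in the direct image of $(\pi_*\Ql)^{\boxtimes s}$. Then $H^i_c(\Conf_sV',\mathcal M_s)=0$ for $i>3s/2+e$.
\end{lem}
\begin{proof}
The cohomology of $V'^{(s)}$ with these coefficients is the anti-invariant part of $H^*_c(I)^{\otimes s}$. Since $\dim H^2_c(I)\le e$, it vanishes above degree $s+e$.

The complement of $\Conf_sV'$ is a union of strata, each with some number $s'\le s-2$ of simple points and at most $(s-s')/2$ multiple points. Fibre such a stratum over the positions of the multiple points. By induction on $s$, its cohomology vanishes above degree $3s'/2+e+(s-s')$, which is at most $3s/2+e-1$. The long exact sequence concludes the proof.
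\end{proof}

\begin{prop}\label{weighted}
The expression \eqref{trace} is $O(q^{e-n/(6e^3)})$. For fixed $\GG$, $S$, $n$ and covers $\JJ_i$, the implied constant is uniform under extension of $k$ and as the $v_i$ vary among places of bounded degree.
\end{prop}
\begin{proof}
Let $w$ be a weight of $H^i_c(\sB_s,\cF)$. By Lemma~\ref{stalk} and Deligne's theorem \cite{De}, we have $w\le i+s$.

We claim that also $w\le2n-s/2+e$. The top cohomology of $R\Gamma_c(X_e)[1]$ is spanned by the fundamental class. It has weight $2e-2$ and lies in the odd degree $2e-3$. All other classes have weight at most $2e-3$. Decompose the cohomology sheaves of $\cF|_{\sB_s}$ according to the number $s_1$ of bubbles that carry the top class, and put $s_2=s-s_1$. Fix the object $y$ of Lemma~\ref{strata} and the other $s_2$ bubbles. The top class has odd degree, so permutations of the $s_1$ bubbles act through the sign, and Lemma~\ref{sign} applies to their positions. Hence
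\[
w\le2(n-es)+2s_2+\Big(\frac{3s_1}2+e\Big)+(2e-2)s_1+(2e-3)s_2=2n-\frac{s_1}2-s_2+e .
\]
This proves the claim.

Adding the first bound to twice the second eliminates $s$. So the weights of $H^i_c(\Hb^+,\cF)$ satisfy $3w\le i+4n+2e$. By Proposition~\ref{vanish}, only $i\le2n-\lfloor n/e^3\rfloor$ occur. Thus $w/2\le n+e-n/(6e^3)$. Finally, the strata and their sheaves vary in constructible families with the $v_i$, so their Betti numbers are bounded.
\end{proof}

\section{Analysis of height zeta functions}\label{sec:zeta}
From now on $G\ne1$ and $e=|G|$. Put $\delta=1/(12e^3)$.

\subsection{Meromorphic continuation}
Let $f_\YY$ be the number of geometric components of the sector $\YY$. Define
\[
\mathcal Z=\sum_{y\in\sigma\text{ full}}\mu(y)=\sum_\nn z_\nn\bt^\nn,\qquad
\Pi=\prod_{\YY\in\cS}(1-t_\YY^{ef_\YY}),\qquad
\Pi\mathcal Z=\sum_\nn\Phi_\nn\bt^\nn .
\]
Let $h_\nn$ be the number of full geometric components of $H_{\nn,\sigma}$ that are stable under Frobenius.

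\begin{thm}\label{main}
\begin{enumerate}
\item For every $\nn$, one has $|\Phi_\nn|\le A^{n+\kappa}q^{e-\delta n}$.
\item If $q$ is large in terms of $|E|$, $g$ and $\kappa$, then $|z_\nn-h_\nn|\le1/2$ for every $\nn$.
\end{enumerate}
\end{thm}

\subsubsection{}
We first prove an estimate that is not uniform in $\nn$.

\begin{lem}\label{larger}
Fix $\GG$, $S$, $\sigma$ and $\nn$. Let $\Phi_\nn(r)$ be the coefficient formed over $F_r$. As $r\to\infty$ with $r\equiv1\bmod m$, one has $\Phi_\nn(r)=O(q^{r(e-\delta n)})$.
\end{lem}
\begin{proof}
The sectors and the $f_\YY$ are the same for all these $r$. We write $q$ for $q^r$, and we consider only points with $|\nn(y)|\le n$. Implied constants are independent of $r$ and $y$. The coefficients of $\sum_y\mu(y)$ are $O(1)$, and the same holds for the gerbes $\GG_i$ of Lemma~\ref{full}.

Put $u_\YY=t_\YY^e$ and $W_y=W_y^U$. Call a function a \emph{unit} if it and its inverse are holomorphic and $O(1)$ on the polydisc $|u_\YY|\le q^{1/4}$. Let $\zeta_\YY$ be the zeta function of the part of $I_y$ in the sector $\YY$. On the polydisc, the Euler factors of $W_y\prod_\YY\zeta_\YY(u_\YY/q)$ are $1+O(q_v^{-3/2})$, so this product is a unit. By the Riemann hypothesis for curves, the numerators of the $\zeta_\YY(u_\YY/q)$ are units. Therefore
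\begin{equation}\label{RH}
W_y=(\text{unit})\cdot\prod_{I'}\big(1-u_{\YY(I')}^{f(I')}\big),
\end{equation}
where $I'$ runs over the connected components of $I_y$, with sector $\YY(I')$ and with $f(I')$ geometric components.

Define the power series $\Theta_y=\Pi/W_y$ for every $y$. If $y$ is full, it is a unit by Lemma~\ref{full}(1). If $y'$ is a lift of any point $y$ to some $\GG_i$, then $D_{y'}=D_y$ and $I_{y'}$ is open and closed in $I_y$. We form $W_{y'}$ with the same $e$, giving each sector of $\GG_i$ the variable of its image. By \eqref{RH}, the quotient $W_y/W_{y'}$ is a unit times a polynomial in the $u_\YY$ of degree at most $e$, with bounded coefficients. In both cases, Cauchy's estimate shows that the coefficients of $\bt$-degree greater than $n/8$ are $O(q^{e-n/(32e)})$, and so are $O(q^{e-\delta n})$.

Each Euler factor of $W_y^{\pm1}$ is a power series in the quantities $q_v^{-1}u_\YY^{\deg v}$, whose coefficients are polynomials in the $a_{v,\YY}(y)$ with bounded coefficients. A product of numbers $a_{v,\YY}(y)$ has the form $\phi(y)$. There are $O(q^j)$ effective divisors of degree $j$. Hence every coefficient of $\bt$-degree $ej$ of $\Theta_y$ or of $W_y/W_{y'}$ has the form
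\begin{equation}\label{expand}
\sum_\phi c_\phi\,\phi,\qquad\sum_\phi|c_\phi|=O(1).
\end{equation}
Here the $c_\phi$ do not depend on the point, and the places of each $\phi$ have total degree at most $j$. In particular these coefficients are $O(1)$ for all points, full or not.

Let $\flat$ denote truncation to $\bt$-degree at most $n/8$. Up to errors $O(q^{e-\delta n})$, we have
\begin{align*}
\Phi_\nn&=[\bt^\nn]\sum_{y\in\sigma\text{ full}}\mu(y)\,W_y\,\Theta_y^\flat\\
&=\sum_i\lambda_i\,[\bt^\nn]\sum_{y'}\mu(y')\,W_{y'}\,(W_y/W_{y'})^\flat\,\Theta_y^\flat .
\end{align*}
The second equality uses Lemma~\ref{full}(4), and $y'$ runs over the points of $\GG_i$ whose image $y$ satisfies $\sigma$.

Expand the two truncated series by \eqref{expand}. Each term has $\bt$-degree at most $n/4$, and its places have total degree at most $n/(4e)$. Expand also the Euler factors of $W_{y'}$ at these places. This adds at most $n/4$ to the degree and leaves $W^V_{y'}$. We obtain a linear combination, of total mass $O(1)$, of expressions \eqref{trace} for the gerbes $\GG_i$ in degrees at least $n/2$. By Proposition~\ref{weighted}, each is $O(q^{e-\delta n})$.
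\end{proof}

\subsubsection{}
We now make the estimate uniform.

\begin{proof}[Proof of Theorem~\ref{main}]
The number $q^nz_\nn$ counts the $k$-points of a union of components of $H_n$. By the trace formula and Proposition~\ref{betti}, for $r\equiv1\bmod m$ we have
\[
\Phi_\nn(r)=\sum_j\epsilon_j\alpha_j^r ,
\]
with at most $A^{n+\kappa}$ terms and $\epsilon_j=\pm1$. Either $|\alpha_j|\le q^{-1/2}$, or $\alpha_j$ is a root of unity and comes from a top cohomology group.

Group the terms by the value of $\alpha_j^m$. By Lemma~\ref{larger}, the sum $\sum\epsilon_j\alpha_j$ vanishes on every group with $|\alpha_j|>q^{e-\delta n}$. Taking $r=1$ gives (1).

The top cohomology contributes $h_\nn$ to $z_\nn$. So the same argument bounds the coefficients of $\Pi\cdot\sum(z_\nn-h_\nn)\bt^\nn$ by $A^{n+\kappa}\min(q^{-1/2},q^{e-\delta n})$. The sum of these bounds over all $\nn$ tends to zero as $q\to\infty$. The coefficients of $1/\Pi$ are $0$ or $1$, and (2) follows.
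\end{proof}

\subsection{Final calculations}
\subsubsection{}
Let $J\subset\cS$, and write
\[
\mathcal Z=\frac{\sum_\nn\Psi_\nn\bt^\nn}{\prod_{\YY\in J}(1-t_\YY^m)} .
\]
Suppose that $q^{\delta/2}\ge A$, and that $c=1$ on $J$ and $c>1$ on $\cS-J$. For small $\eta>0$, evaluate the majorant given by Theorem~\ref{main}(1) at $t_\YY=q^{1-(1-\eta)c(\YY)}$. This gives
\begin{equation}\label{psi}
\sum_\nn|\Psi_\nn|\,q^{n-(1-\eta)\,c\cdot\nn}\ll A^\kappa .
\end{equation}
The implied constant and $\eta$ depend only on $q$, $|E|$, $g$ and the values of $c$. For lower bounds we need components.

\begin{lem}\label{comp}
Let $y_0\in\sigma$. There is an integer $m_0\ge1$ such that $H_{\nn(y_0)+\bl,\sigma}$ has a Frobenius-stable geometric component for every $\bl\in m_0\NN^\cS$. If all entries of $\nn(y_0)+\bl$ are positive, this component is full.
\end{lem}
\begin{proof}
By the Chebotarev theorem, if $m_0$ is sufficiently divisible, then in every positive degree divisible by $m_0/e$ there are at least $|\cS|$ places of $U-D_{y_0}$ that split completely in $I_{y_0}$. Placing bubbles at such places gives, by Lemma~\ref{strata}, a $k$-point of $\Hb_{\nn(y_0)+\bl,\sigma}$. Since $\Hb$ is normal, this point lies on a unique geometric component. The component is stable under Frobenius, and so is the set of geometric sectors that occur as its inertia. The last assertion follows from Lemma~\ref{full}(2).
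\end{proof}

\subsubsection{}
The following summation serves for all three theorems.

\begin{lem}\label{sum}
Let $J\neq\emptyset$ be finite. Let $\lambda\colon\ZZ^J\to\ZZ^d$ be a linear map of rank $d$ whose kernel contains a vector with positive entries, and put $b=|J|-d$. Let $(\omega_\xi,h_\xi,u_\xi)$ be a countable family in $\RR\times\RR\times\ZZ^d$. Suppose that $h_\xi$ is bounded below, that $|u_\xi|\ll1+|h_\xi|$, and that $\sum_\xi|\omega_\xi|q^{-(1-\eta)h_\xi}<\infty$ for some $\eta>0$. Put
\[
N(q^x)=\sum_\xi\omega_\xi\sum_{\substack{\bl\in m\NN^J,\ \lambda(\bl)=u_\xi\\ h_\xi+|\bl|\le x}}q^{|\bl|}.
\]
If $N(B)\gg B(\log B)^{b-1}$, then $N$ has type $b$.
\end{lem}
\begin{proof}
The number of $\bl$ with $\lambda(\bl)=u$ and $|\bl|=s$ is $O((1+s)^{b-1})$. It is a vector partition function, so it is quasi-polynomial in $(u,s)$ on each of finitely many cones \cite{St}. Hence, for some $C_1$ and all $s\ge C_1(1+|u|)$, it is a quasi-polynomial in $s$ of degree at most $b-1$. Its period is independent of $u$, and its coefficients grow polynomially in $u$. For $x\ge h_\xi$, the inner sum is therefore
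\[
q^{x-h_\xi}\sum_{i<b}C_{i,\xi}(x)\,x^i+O\big(q^{C_2(1+|h_\xi|)}\big),
\]
where the $C_{i,\xi}$ have a common period and are bounded by a polynomial in $|h_\xi|$.

Fix a small $\varepsilon>0$. The indices with $h_\xi>\varepsilon x$ contribute $O(q^{x-\eta\varepsilon x/2})$, both to $N(q^x)$ and to the sum of the main terms. The errors from the remaining indices add up to $O(q^{(C_2+1)\varepsilon x})$. This gives the expansion. The lower bound and periodicity give $\inf C_{b-1}>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Take $S=S_0$. Let $Z$ be the set of points that are not full, and let $J=\{\YY\mid c(\YY)=1\}$. The height of $y$ is $q^{c\cdot\nn(y)}$. By Lemma~\ref{full}(1), the counting function is a constant multiple of
\[
\sum_\sigma\sum_{c\cdot\nn\le\log_qB}q^nz_\nn .
\]
This has the form in Lemma~\ref{sum}, with $d=0$, $\xi=(\sigma,\nn)$, $\omega_\xi=q^n\Psi_\nn$ and $h_\xi=c\cdot\nn$. The convergence hypothesis is \eqref{psi}.

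Apply Lemma~\ref{comp} to a rational point. By Theorem~\ref{main}(2), there are $\sigma$ and $\nn_1$ such that $z_\nn\ge1/2$ for all $\nn\in\nn_1+m_0\NN^J$. This gives the lower bound $B(\log B)^{|J|-1}$.
\end{proof}

\section{Stacks of positive dimension}\label{sec:pos}
After passing to $F_r$, we again write $F$ and $q$ for $F_r$ and $q^r$. The invariants $|E|$, $g$ and $\kappa$ do not change.

\subsection{Gerbes over toric stacks}
Let $\XX$ be as in Theorem~\ref{thmB}. By Theorem~\ref{thmA}, we may assume that $d=\dim\XX\ge1$. The stack $\XX$ is a gerbe, with stabilizer $G_0$ say, over a toric stack $\XX^{\rig}$ with trivial generic stabilizer. The latter is given by a lattice $N\cong\ZZ^d$, a complete simplicial fan $\Sigma$, and vectors $b_\rho\in N$ on the rays $\rho\in\Sigma(1)$. Let $T$ be its torus, and let $\TT\subset\XX$ be the preimage of $T$.

We use the description in \cite[Section 3]{DY3}. Write $u\in N$ as $\sum a_\rho(u)b_\rho$ in a cone containing it. The sectors of $\XX^{\rig}$ correspond to the finite set $\Boxx$ of those $u$ with all $a_\rho(u)<1$. A point of $T(F)$ has valuations $u_v\in N$. Its local anticanonical height is $q_v^{\sum a_\rho(u_v)}$. Its residue is $\sum\{a_\rho(u_v)\}b_\rho$, which has age $\sum\{a_\rho(u_v)\}$.

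\subsubsection{}
We first reduce to a finite gerbe.

\begin{lem}\label{kummer}
There are arbitrarily large integers $l$ prime to $p$ for which $\TT\cong T\times_{BT[l]}\GG$. Here $T\to BT[l]$ classifies the Kummer cover, and $\GG\to BT[l]$ is a gerbe with stabilizer $G_0$.
\end{lem}
\begin{proof}
Since $\XX^{\rig}$ is tame, some power map of $T$ of degree prime to $p$ extends to a morphism from a smooth complete toric variety to $\XX^{\rig}$. Such a variety is geometrically simply connected. So the band of $\TT$ is trivial over the limit $\widetilde T$ of all prime-to-$p$ Kummer covers of $T$ over a separable closure of $F$.

The scheme $\widetilde T$ has no non-trivial prime-to-$p$ torsors, and $H^2(\widetilde T,-)$ vanishes on the centre of $G_0$. Thus the gerbe is trivial over $\widetilde T$, and its fundamental group there is $G_0\times\pi_1(\widetilde T)$. The second factor is the kernel of the maximal prime-to-$p$ quotient, so it is normal in $\pi_1(\TT)$. The quotient by it is an extension of $(\varprojlim T[l])\rtimes\Gamma_F$ by $G_0$. This extension comes from $T[l]\rtimes\Gamma_F$ for all sufficiently divisible $l$.
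\end{proof}

Choose $l$ such that $\Boxx\cup\{b_\rho\}$ injects into $N/lN$. Then $\GG$ is a finite gerbe over $F$, whose stabilizer is an extension of $T[l]$ by $G_0$. Choose $S_0\ni\infty$ such that everything spreads out over its complement.

Every sector of $\GG$, including the untwisted one, lies above an element of $N/lN$. A \emph{local class} is a pair $\alpha=(u,\YY)$, where $u\in N$ and $\YY$ is a sector of $\GG$ above $u\bmod l$. A point of $\TT(F)$ has a local class at every $v\notin S_0$.

\begin{lem}\label{types}
For $v\notin S_0$, the local height of a point of $\TT(F)$ is $q_v^{w(\alpha)}$, where $w(\alpha)$ depends only on its local class. The trivial class has $w=0$. The set $J$ of classes with $w=1$ has $\#\Sigma(1)+j_c(\XX)$ elements, and their sectors in $\GG$ are twisted and distinct. For some $\gamma>0$, all other classes satisfy $w\ge1+\gamma$ and $w\gg|u|$.
\end{lem}
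\begin{proof}
Fix $u\in N$. For a geometric point $x$ of $T$, consider the isomorphism classes of lifts to $\TT$ of the punctured arc $z\mapsto x\,u(z)$. Along a tame \'etale gerbe, the lifts of a punctured arc correspond to the lifts of its twisted $0$-jet. So these classes form a finite \'etale scheme $I_u\to T$. It is the pullback of the relative coarse space of $\JJ_0\XX\to\JJ_0\XX^{\rig}$, and also of that of $\JJ_0\GG\to\JJ_0BT[l]$.

The map from $T$ to the relevant sector of $BT[l]$ is a $T$-torsor. Its fibres are connected, so the components of $I_u$ are the sectors of $\GG$ above $u$. Each component maps to a single sector of $\XX$. Hence the residue in $\XX$ is a function $\psi(\alpha)$ of the local class, and
\[
w(\alpha)=\sum_\rho\lfloor a_\rho(u)\rfloor+(\age+c)(\psi(\alpha)).
\]
Since $c$ is adequate, $w=1$ occurs in exactly two cases. Either $u=b_\rho$ and $\psi(\alpha)$ is untwisted, or $u\in\Boxx$ and $(\age+c)(\psi(\alpha))=1$.

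For $u=b_\rho$, the untwisted sector pulls back to a section of $I_u\to T$, so it gives one class. For $u\in\Boxx$, the map from $T$ to the sector $u$ of $\XX^{\rig}$ is a torsor under a torus over the dense orbit. So the components of $I_u$ also correspond bijectively to the sectors of $\XX$ above $u$. This gives the size of $J$. The remaining assertions follow from the choice of $l$ and the formula for $w$.
\end{proof}

\subsubsection{}
\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $Z$ consist of the points outside $\TT$ and the points whose image $y\in\GG(F)$ is not full. It is thin, by Lemma~\ref{full}(3) and because $\TT\to\GG$ has geometrically connected fibres.

The fibre above $y$ is a $T$-torsor, which is trivial by Hilbert's Theorem 90. Every divisor of degree zero on $\PP^1$ is principal. So the valuations of the points of this fibre are exactly the finitely supported families $(u_v)$ that have the residues modulo $l$ prescribed by $y$ and satisfy $\sum_v u_v\deg v=0$. Each family occurs $(q-1)^d$ times. For full $y$, the automorphism groups of $y$ and of the points above it have constant orders. Up to a constant factor, we are therefore counting pairs $(y,(u_v))$.

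Given a pair, let $S$ be the union of $S_0$ with the places where $w>1$. Record the datum $\xi_0=(S,(u_v)_{v\in S},\sigma)$, where $\sigma$ is the condition that $y$ satisfies at $S$. It determines the product $q^{h_0}$ of the local heights at $S$. Identify $J$ with a set of sectors of $\GG$, and define $\lambda\colon\ZZ^J\to N$ by $(u,\YY)\mapsto u$. The pairs with datum $\xi_0$ correspond to the full $y\in\sigma$ such that, relative to $S$,
\[
\nn(y)\in\NN^J\qquad\text{and}\qquad\lambda(\nn(y))+\sum_{v\in S}u_v\deg v=0 .
\]
Their heights are $q^{h_0+|\nn(y)|}$.

Set the variables outside $J$ equal to zero in $\mathcal Z$. The count then has the form in Lemma~\ref{sum}, with
\[
\xi=(\xi_0,\nn),\quad\omega_\xi=q^n\Psi_\nn,\quad h_\xi=h_0+n,\quad u_\xi=-\lambda(\nn)-\sum_{v\in S}u_v\deg v .
\]
The hypothesis on $\lambda$ holds because $\Sigma$ is complete. By \eqref{psi}, the convergence hypothesis reduces to the convergence of $\sum_{\xi_0}A^{\deg S}q^{-(1-\eta)h_0}$. The places of $S_0$ contribute a finite factor to this sum. The other places contribute at most
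\[
\prod_{v\notin S_0}\Big(1+O\big(A^{\deg v}q_v^{-(1-\eta)(1+\gamma)}\big)\Big),
\]
which converges when $q^{\gamma/2}\ge A$ and $\eta$ is small. Moreover $b=|J|-d=\rho(\XX)+j_c(\XX)$.

It remains to prove the lower bound. Apply Lemma~\ref{comp} over the original field, and then the Lang--Weil estimate. For all large $r$ we obtain a point $y_1\in\GG(F_r)$, with $\deg D_{y_1}$ independent of $r$, that has inertia in every geometric sector. Put $S=S_0\cup D_{y_1}$, and let $\sigma$ be the condition that $y_1$ satisfies. Every object satisfying $\sigma$ is full, by Lemma~\ref{full}(2). The invariant $\kappa$ is independent of $r$. By Lemma~\ref{comp} and Theorem~\ref{main}(2), we have $z_\bl\ge1/2$ for all $\bl\in m_0\NN^J$.

Fix $(u_v)_{v\in S}$ with the residues prescribed by $y_1$ and with $\sum u_v\deg v=0$; this is possible by adjusting $u_\infty$. For $\bl\in m_0\NN^J\cap\ker\lambda$ we get $\gg q^{|\bl|}$ points of height $\ll q^{|\bl|}$. Summing over $\bl$ gives the lower bound $B(\log B)^{b-1}$.
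\end{proof}

\subsection{Arbitrary stacks with generic stabilizer}
\begin{proof}[Proof of Theorem~\ref{thmC}]
Over a dense affine open subset $X^\circ$ of the coarse space, the stack is $\XX^\circ=[Y/E]$, where $1\to G\to E\to Q\to1$ is exact and $Y\to X^\circ$ is a $Q$-torsor. We may assume that $Y$ is defined by one monic polynomial, and that these data spread out over $C-S_0$.

For $x\in X^\circ(F)$, the fibre is the finite gerbe $\GG_x=[Y_x/E]$. Let $S_x$ consist of $S_0$ and the places where $x$ does not reduce into $X^\circ$. Let $h(x)\ge0$ be the logarithmic height, to base $q$, for a fixed projective embedding. The equations of the boundary bound $\deg S_x$, and the discriminant of the polynomial bounds that of $Y_x$. Hence
\[
\kappa_x\le C_3(h(x)+1),\qquad\#\{x\mid h(x)\le s\}\le q^{C_3(s+1)},
\]
with $C_3$ independent of $r$.

Let $Z$ consist of the points outside $\XX^\circ$, and of those for which $\Gamma_F$ has smaller image in $E\times\ZZ/m$ than $\pi_1(\XX^\circ)$. This set is thin. Its complement is the union of the sets of full points of certain fibres $\GG_x$, and for these fibres the twisted sectors of $\GG_x$ correspond bijectively to the dominant twisted sectors of $\XX$. A point of $\XX^\circ$ lies outside $Z$ exactly when its geometric image in $E$ is maximal. So a point outside $Z$ stays outside $Z$ under extension of constants.

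Let $y$ lie in such a fibre. At $v\notin S_x$, its residue in $\XX$ is its residue in $\GG_x$. At $v\in S_x-S_0$, its residue is determined by the condition $\sigma$ that it satisfies. Thus
\[
H_{L,c}(y)=q^{h(x,\sigma)+c\cdot\nn(y)},\qquad h(x,\sigma)\ge\log_qH_L(x)-\dim\XX\cdot\deg S_x,
\]
where we used $c\ge-\age\ge-\dim\XX$. The count has the form in Lemma~\ref{sum}, with $d=0$, $|J|=b$ and $\xi=(x,\sigma,\nn)$. By \eqref{psi}, the convergence hypothesis follows from
\[
\sum_xA^{\kappa_x}\,q^{\dim\XX\cdot\kappa_x}\,H_L(x)^{-(1-\eta)}<\infty .
\]
Since $A\le q$, this holds when $L-L_0$ is ample, for a fixed large multiple $L_0$ of the hyperplane class.

By hypothesis there is a point outside $Z$ over the original field. For large $r$, the proof of Theorem~\ref{thmA} applies to its fibre. This fibre alone gives the lower bound $B(\log B)^{b-1}$.
\end{proof}

\begin{rem}\label{ab}
\normalfont
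In the notation of \cite[Sections 8 and 9]{DY1}, the pairs in Theorem~\ref{thmC} satisfy $a(L,c)=1$ and $b(L,c)=b$. Indeed, the class $(L,c)+K_{\XX,\mathrm{orb}}$ has line bundle part $L+\omega_\XX$, which we may assume to be ample, and its coordinates on the twisted sectors are $\age+c-1$. A class with ample line bundle part and non-negative coordinates is pseudo-effective. Conversely, the Kummer torsors $w^e=f$ in the fibres $\GG_x$ form covering families of stacky curves that meet only one dominant twisted sector. So the coordinates of the dominant sectors are non-negative on the orbifold pseudo-effective cone. Our class therefore lies in the relative interior of a face of codimension $b$.
\end{rem}

\end{document}
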